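# Antipode Preserving Maps: the Invariant Circle Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the irrational rotation numbers of the invariant circles in the Bonifant–Buff–Milnor family of antipode preserving cubic maps. The answer is a new arithmetic condition. It is strictly weaker than the Brjuno condition, and depends on the parity of the denominators of the convergents. The same condition is necessary and sufficient for invariant circles to persist under all antipode preserving holomorphic perturbations of a rotation. When it holds, the corresponding limb is nontrivial and there is no fjord.

**Contents.** 1. Introduction. 2. Semi-Brjuno Numbers. 3. Renormalization. 4. Existence of Invariant Circles. 5. The Circle Map Attached to an Invariant Circle. 6. Necessity of the Arithmetic Condition. 7. Limbs and Fjords. Appendix.

## 1. Introduction.

A theorem of Risler [R], building on work of Arnold and Yoccoz, has the following consequence:

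> *Let $t$ be a Brjuno number. A holomorphic map of an annulus which is close enough to the rotation $z\mapsto e^{2\pi it}z$ has, after multiplication by a suitable constant, an invariant Jordan curve with rotation number $t$.*

For maps which commute with $z\mapsto 1/\bar z$, no arithmetic condition is needed, since the unit circle is invariant. We consider instead the **antipodal map** $\mathcal A(z)=-1/\bar z$. It has no fixed points, so it provides no curve in advance. The model family is
$$f_q(z)=z^2\,\frac{q-z}{1+\bar qz},$$
which was studied by Bonifant, Buff and Milnor [BBM]. We recall their picture.

- The $q^2$-plane is compactified by a circle of points $\infty_t$. As $q^2\to\infty_t$, the map $f_q$ tends to the rotation through $t$.
- The central hyperbolic component $\mathcal H_0$ consists of the maps with Jordan curve Julia set. Its complement is a disjoint union of compact connected **limbs** $\mathcal L_t\ni\infty_t$.
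- If $t$ is rational with odd denominator, a parameter ray in $\mathcal H_0$ lands at $\infty_t$ through a **fjord**. For even denominators one finds tongues instead.
- Herman rings occur, but only with Brjuno rotation numbers. Their parameters form hairs, and Lim [L] has shown that the hairs of bounded type land.

They also ask about irrational fjords. We will see that the contrast between odd and even denominators continues at irrational $t$, and that the Brjuno condition is not the dividing line.

**Definition 1.1.** An **invariant circle** for a holomorphic map commuting with $\mathcal A$ is a quasicircle $\Gamma=\mathcal A(\Gamma)$ which separates $0$ from $\infty$, contains no critical point, and maps homeomorphically onto itself. Its rotation number is measured counterclockwise around $0$.

**Definition 1.2.** For irrational $t=[0;a_1,a_2,\dots]$, set $\alpha_0=t$ and $1/\alpha_k=a_{k+1}+\alpha_{k+1}$. Let $p_k/n_k$ be the convergents, with $n_{-1}=0$ and $n_0=1$. Call $k$ an **even** or **odd level** according to the parity of $n_k$. A sequence $(\gamma_k)$ is **allowed** if $\gamma_k=\alpha_k$ for all $k$, except that at even levels we may instead take any $\gamma_k$ with $\alpha_k<\gamma_k\le 1/2$. Put
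$$Y(t)=\inf_{(\gamma_k)\ \text{allowed}}\ \sum_{k\ge0}\gamma_0\cdots\gamma_{k-1}\log\frac1{\gamma_k}.\tag{1}$$
We call $t$ **semi-Brjuno** if $Y(t)<\infty$.

The choice $\gamma_k=\alpha_k$ gives the usual Brjuno function $B(t)$. Thus the condition says, roughly, that $t$ can be made Brjuno by lowering partial quotients which follow even denominators.

**Theorem 1.3. Invariant Circle Theorem.** *For irrational $t\in(0,1)$, the following are equivalent.*

**(a)** *$t$ is semi-Brjuno.*

**(b)** *There is an $h>0$ with the following property. If $f$ is an injective holomorphic map from $\{e^{-h}<|z|<e^h\}$ to $\mathbb C\setminus\{0\}$ which commutes with $\mathcal A$ and is homotopic to the inclusion, then $e^{2\pi i\omega}f$ has an invariant circle with rotation number $t$ for some real $\omega$.*

**(c)** *For every large $R$, some $f_q$ with $|q|=R$ has an invariant circle with rotation number $t$.*

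**(d)** *Some $f_q$ has an invariant circle with rotation number $t$.*

*In (b) and (c) the circle can be taken $C^1$, and it suffices that $h$ or $\log R$ be at least $C(Y(t)+1)$, where $C$ is an absolute constant.*

So the family $f_q$ plays the role which the quadratic polynomials play in Yoccoz's theorem [Y1] on Siegel disks: it is as bad as any other family.

### Outline of the Main Concepts and Results.

Section 2 compares the new condition with Brjuno's.

Sections 3 and 4 prove (a) ⇒ (b) ⇒ (c). The renormalization scheme is that of Yoccoz [Y1], [Y2] and Risler [R]; compare [GY]. For real circle maps, Yoccoz found that a very large partial quotient turns an annulus of height $h$ into one of height exponential in $h$. We show that this gain survives at even levels, although there is no invariant real axis. The reason is that the return map then has an antiholomorphic square root.

Sections 5 and 6 prove (d) ⇒ (a). The basic inequality has a form familiar from the study of polynomial Siegel disks ([Y1], [BC], [DLZ]). Here it comes from an estimate of a Dirichlet integral.

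Section 7 returns to the parameter plane.

**(Theorems 7.1 and 7.2.)** *If $t$ is semi-Brjuno, then $\mathcal L_t$ contains a continuum of maps with invariant circles which joins $\infty_t$ to the circle $\log|q|=C(Y(t)+1)$. No path in $\mathcal H_0$ lands at $\infty_t$. In particular there is no $t$-fjord.*

We do not prove that a fjord exists whenever $Y(t)=\infty$. This is left as Conjecture 7.4.

Throughout, $C$ and $c$ denote positive constants which may change from line to line, and $\asymp$ means equality up to a bounded factor.

## 2. Semi-Brjuno Numbers.

Set $\beta_k=\alpha_0\cdots\alpha_k=|n_kt-p_k|$ and $\beta_{-1}=1$. Recall that $1/2\le n_k\beta_{k-1}\le1$. Every allowed sequence satisfies
$$\gamma_k\ge\alpha_k,\qquad \gamma_k\gamma_{k+1}\le1/2.\tag{2}$$
Hence
$$\sum_{n_k\ \text{odd}}\beta_{k-1}\log(1/\alpha_k)\ \le\ Y(t)\ \le\ B(t).$$
The next two examples show that the three finiteness conditions are all different.

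**Example 2.1.** For $t=[0;2,b_1,2,b_2,\dots]$, each $b_i$ follows an even denominator. Taking $\gamma_k=\max(\alpha_k,1/2)$ at even levels gives $Y(t)\le4\log3$, however fast the $b_i$ grow. For $[0;b_1,2,b_2,2,\dots]$, each $b_i$ follows an odd denominator, so this number is semi-Brjuno only if it is Brjuno.

**Example 2.2.** At a sparse infinite set of even levels $k$, take $a_{k+2}\ge\exp\exp(kn_k)$ and $a_{k+1}\ge2^k\log a_{k+2}$. Let all other partial quotients be $1$. The sum over odd levels converges. But $\log(1/\gamma)+\gamma y\ge\log y$ for all $\gamma,y>0$, so terms $k$ and $k+1$ of (1) together contribute at least $k/2$. Thus $Y(t)=\infty$.

## 3. Renormalization.

In this section and the next, all constants are absolute. In the coordinate $z=e^{2\pi ix}$, the antipodal map is $x\mapsto\bar x+1/2$. Renormalization changes the form of this symmetry, so we need a larger class. Let $T(x)=x+1$ and $\Pi_h=\{|\operatorname{Im}x|<h\}$.

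**Definition 3.1.** A **system of height** $h$ is a pair of maps $F,S:\Pi_h\to\mathbb C$ commuting with $T$, with $F$ holomorphic and $S$ antiholomorphic, such that
$$|F'-1|\le1,\qquad|S'-1|\le1,\qquad|F(0)|\le10,\qquad\int_0^1\operatorname{Im}S(x)\,dx=0,$$
and such that $FS=SF$ and $S^2=T^\mu F^\nu$ near the real axis. Here $S'=\partial S/\partial\bar x$, and the **type** $(\mu,\nu)$ is $(1,0)$, $(0,1)$ or $(1,1)$. The **drift** $\tau$ is the real part of the mean of $F(x)-x$ on $[0,1]$. The system is **rigid** if $F(x)=x+\tau$ and $S(x)-\bar x$ is constant.

Heights will always be large. By Fourier expansion, $F(x)-x$ and $S(x)-\bar x$ differ from their means by $O(e^{-2\pi(h-|\operatorname{Im}x|)})$. The second mean is a real number $s$. The relations show that the first mean is $\tau+O(e^{-2\pi h})$, and that $2s=\mu+\nu\tau+O(e^{-2\pi h})$. So for $C\le L\le h-2$,
$$|F-x-\tau|,\ \ |S-\bar x-s|,\ \ |F'-1|,\ \ |S'-1|,\ \ |F''|\ \le\ e^{-L}\quad\text{on }\Pi_{h-L}.\tag{3}$$

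We use a standard form of the Fatou coordinate.

**Lemma 3.2.** *Let $\eta$ be small and $H\ge\eta^{-2}$. Suppose that $G$ is holomorphic for $|\operatorname{Re}\xi|<4H$, $|\operatorname{Im}\xi|<H$, with $|G(\xi)-\xi-1|\le\eta$. Then there is a holomorphic $\chi$, defined for $|\operatorname{Re}\zeta|<2H$, $|\operatorname{Im}\zeta|<(1-C\eta)H$, with*
$$\chi(0)=0,\qquad|\chi'-1|\le C\eta,\qquad\chi(\zeta+1)=G(\chi(\zeta)).$$
*It depends continuously on $G$, and is the identity if $G=T$.*

**Proof.** The map $\sigma+iy\mapsto iy+\sigma(G(iy)-iy)$, for $0\le\sigma\le1$ and $|y|\le H-1$, is a quasiconformal parametrization of a fundamental domain. Extend its Beltrami coefficient periodically, and by zero for larger $|y|$. Solving the Beltrami equation gives a univalent $\Phi$ with $\Phi(0)=0$ and $\Phi\circ G=\Phi+1$, depending continuously on $G$.

Orbits have slope $O(\eta)$. Hence this equation extends $\Phi$ univalently to $|\operatorname{Re}\xi|<3H$, $|\operatorname{Im}\xi|<(1-C\eta)H$. Koebe's theorem on disks of radius $1/\eta\le\eta H$ gives $1=\Phi(G\xi)-\Phi(\xi)=\Phi'(\xi)(1+O(\eta))$. Take $\chi=\Phi^{-1}$. ∎

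**Proposition 3.3.** *Let $\delta>0$ be small enough. Fix a type, an irrational $\alpha\in(0,1)$ with $a=\lfloor1/\alpha\rfloor$, and heights $h,h_1\ge10\delta^{-4}$. Assume either*

**(I)** *$\log(1/\alpha)\le h/10$ and $h_1\le(1-2\delta)\big(h-2\log\frac1{\alpha\delta}\big)/\alpha$, or*

**(II)** *$\log(1/\alpha)\ge h/10$, $\ h_1\le\frac12e^{h/50}$, and the type is $(0,1)$.*

*Then the systems of height $h$ have a continuous **period** $\mathcal T\in[0,\infty]$ with the following properties. Call a system **admissible** if $|\mathcal T-1/\alpha|\le\delta$.*

1. *If $\tau>\alpha+1.01\delta$, then $\mathcal T<1/\alpha-\delta$. If $\tau<\alpha-1.01\delta$, then $\mathcal T>1/\alpha+\delta$.*
2. *An admissible system has a **renormalization** $(F_1,S_1)$, depending continuously on it. This is a system of height $h_1$, type $(a\mu+\nu\bmod2,\ \mu)$, and drift $\mathcal T-a+O(\delta^2)$.*
3. *There is a holomorphic $\Psi$, defined for $-10<\operatorname{Re}\zeta<a+10$, $|\operatorname{Im}\zeta|<1$, with*
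$$\Psi(\zeta+1)=F(\Psi(\zeta)),\qquad\Psi(F_1(\zeta)+a)=\Psi(\zeta)+1,$$
$$|\Psi(0)|\le C\delta^2,\qquad|\arg\Psi'|\le C\delta^2,\qquad|\Psi'|\le(1+2\delta)\max(\alpha,1/2).$$
4. *The rigid system with drift $\alpha$ has period $1/\alpha$. Its renormalization is rigid, with drift $1/\alpha-a$.*

**Proof.** Let $j=\lfloor(a\mu+\nu)/2\rfloor$. In each case we will define $\mathcal T$ and check property 1. For an admissible system we will then find a number $v$ with $|\arg v|\le C\delta^2$, a height $H$, and a map $\Psi$, as follows.

- **(i)** $\Psi$ is defined for $-H<\operatorname{Re}\zeta<H+a+j$, $|\operatorname{Im}\zeta|<(1-C\delta^2)H$. It satisfies $\Psi(\zeta+1)=F\Psi(\zeta)$ and the three inequalities of property 3.
- **(ii)** $\Psi'=v(1+O(\delta^2))$ wherever $\operatorname{Re}\zeta$ is within $H$ of $0$, $j$ or $a$.
- **(iii)** $\Psi(0)+1-\Psi(a)=v(\mathcal T-a+O(\delta^2))$, and $S\Psi(0)-\Psi(j)=v(\sigma+O(\delta^2))$ with $\sigma$ real and bounded.

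### Case I. The linear step.

Set $\mathcal T=1/\tau$ if $\tau>0$, and $\mathcal T=\infty$ otherwise. Property 1 is immediate.

For an admissible system, put
$$v=\tau,\qquad L=2\log\frac1{\alpha\delta},\qquad H=(1-\delta)(h-L)/\alpha.$$
Then $\tau H\le h-L$ and $H\ge\delta^{-4}/\alpha$. By (3), Lemma 3.2 applies to $G(\xi)=F(\tau\xi)/\tau$ with $\eta=2\delta^2$. The map $\Psi=\tau\chi$ satisfies (i) and (ii).

For $0\le i\le a$ we have $\Psi(i)=F^i(0)=i\tau+O(ae^{-L})=\tau(i+O(\delta^2))$. This gives (iii), since $(s-j\tau)/\tau$ is real and bounded.

### Case II. The exponential step.

Here $S^2=F$ and $j=0$. Put $H=e^{h/50}$ and $\varepsilon=e^{2-h}$, so that the quantities in (3) are at most $\varepsilon$ on $\Pi_2$. Write $U=S-\mathrm{id}$ and $V=F-\mathrm{id}$. Then
$$\operatorname{Im}U(x)=-2\operatorname{Im}x+O(\varepsilon),\qquad U(x)-U(y)=-2i\operatorname{Im}(x-y)+O(\varepsilon|x-y|).\tag{4}$$
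So there is a unique $b\in\Pi_1$ on the imaginary axis with $U(b)$ real, and $|b|\le\varepsilon$. Moreover
$$V(b)=U(b)+U(Sb)=2U(b)(1+O(\varepsilon)).$$

**First Step (Orbits near the axis).** Suppose that $|\tau|\le e^{-h/20}$. Then $|V|\le2e^{-h/20}$ on $\Pi_2$, so both $H|V|$ and $\varepsilon H$ are far smaller than $\delta^2$. Let $x\in\Pi_1$ satisfy $\operatorname{Re}V(x)>0$ and $|U(x)|\le10H|V(x)|$, and put $x_i=F^i(x)$. We claim that, as long as $\operatorname{Re}(x_i-x)\le3$, the orbit stays in $\Pi_1$ and
$$|\arg V(x_i)|\le C\varepsilon H,\qquad\frac UV(x_i)=\frac UV(x)\,(1+O(\varepsilon H)),\qquad(F^i)'(x)=\frac{V(x_i)}{V(x)}(1+O(\varepsilon)).\tag{5}$$

Suppose inductively that $|U|\le20H|V|$ at an orbit point $y$. By (4), both $y$ and $Sy$ lie in $\Pi_1$. Commutation gives
$$V(Sy)=S(Fy)-S(y)=\overline{V(y)}\,(1+O(\varepsilon)),$$
while $|V(Sy)-V(y)|\le\varepsilon|U(y)|$. Hence $|\operatorname{Im}V(y)|\le C\varepsilon H|V(y)|$.

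Next, $U(Fy)=F(Sy)-F(y)$ and $V(Fy)=F(Fy)-F(y)$. Since $|F''|\le\varepsilon$,
$$U(Fy)=U(y)F'(y)\big(1+O(\varepsilon H|V(y)|)\big),\qquad V(Fy)=V(y)F'(y)\big(1+O(\varepsilon|V(y)|)\big).$$
Thus all the steps $V(x_i)$ point almost exactly to the right, and so $\sum|V(x_i)|\le C$. Multiplying the last two estimates along the orbit proves (5) and continues the induction. Note that the number of steps plays no role.

**Second Step (The period).** If $U(b)>0$, the real parts of the points $F^i(b)$ increase. Let $\mathcal T$ be the time at which their linear interpolation reaches $1$. Put $\mathcal T=\infty$ if this never happens, or if $U(b)\le0$.

For $|\tau|\le e^{-h/20}$ this makes sense by the First Step. For $\tau\ge e^{-h/20}$ it makes sense by (3), and then $\mathcal T\le2/\tau<1/\alpha-1$. For $\tau\le-e^{-h/20}$ we have $U(b)<0$. The function $\mathcal T$ is continuous, since $b$ is fixed when $U(b)=0$. Property 1 follows, and admissible systems have $|\tau|\le e^{-h/20}$.

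**Third Step (The coordinate).** For an admissible system let $v=V(b)$. Lemma 3.2 applies to $G(\xi)=(F(b+v\xi)-b)/v$ with $\eta=\delta^2$. Set $\Psi=b+v\chi$.

By (4), the First Step applies to $x=\Psi(\zeta)$ whenever $|\operatorname{Re}\zeta|\le1$. Extend $\Psi$ by $\Psi(\zeta+i)=F^i\Psi(\zeta)$ for $0\le i\le a+H$. By (5), as long as this is possible,
$$\Psi'=(V\circ\Psi)(1+O(\delta^2)).\tag{6}$$
During this time the orbit of $b$ has real part at most $1.1$. By (6) and continuity in $\zeta$, the other orbits stay within $CHe^{-h/20}$ of it. So the extension is indeed possible, and (i) holds.

Let $b^*=\Psi(a)$. By (5), $\operatorname{Im}U(b^*)=O(\varepsilon H|V(b^*)|)$, while $\operatorname{Im}U(b+1)=0$. Together with (4) and the definition of $\mathcal T$, this gives
$$b+1-b^*=V(b^*)\big(\mathcal T-a+O(\varepsilon H)\big).$$
Since $V$ is periodic and $|V'|\le\varepsilon$, we have $V=v(1+O(\varepsilon H))$ within distance $10H|v|$ of $b+1$, and this region contains $b^*$. Now (6) gives (ii). Property (iii) also follows, with $\sigma=1/2$.

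### The new system.

In both cases define
$$\Psi(F_1(\zeta)+a)=\Psi(\zeta)+1,\qquad\Psi(S_1(\zeta)+j)=S\Psi(\zeta).$$
By (ii) and (iii), this makes sense for $|\operatorname{Re}\zeta|\le2$, $|\operatorname{Im}\zeta|<(1-C\delta^2)H$, and $F_1'$ and $S_1'$ are $1+O(\delta^2)$. Both maps commute with $T$, because $T$ and $S$ commute with $F$. So they extend to the full strip.

The relations for $(F,S)$ become $F_1S_1=S_1F_1$ and $S_1^2=T^{a\mu+\nu-2j}F_1^\mu$. By (iii), $F_1(0)=\mathcal T-a+O(\delta^2)$ and $\operatorname{Im}S_1(0)=O(\delta^2)$. A vertical translation of $\zeta$ by $O(\delta^2)$ makes the mean of $\operatorname{Im}S_1$ vanish, and the remaining height exceeds $h_1$. Continuity and property 4 are clear from the construction. ∎

## 4. Existence of Invariant Circles.

Fix an irrational $t\in(0,1)$, a small $\delta$, a type, and a sequence $(\gamma_k)$ for which the sum in (1) is finite. For type $(1,0)$ any allowed sequence may be used. For the other types we take $\gamma_k=\alpha_k$. Put $\delta_k=(0.95)^k\delta$ and
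$$y_k=\sum_{l\ge k}\gamma_k\cdots\gamma_{l-1}\Big(\log\frac1{\gamma_l}+\delta_l^{-4}\Big)=\log\frac1{\gamma_k}+\delta_k^{-4}+\gamma_ky_{k+1}.$$
These sums converge by (2), since $0.95^{-4}<\sqrt2$. Choose $\Lambda\ge400$ and define the heights
$$h_k=\Lambda_ky_k,\qquad\Lambda_k=\Lambda\prod_{i<k}(1-2\delta_i)\ge\Lambda/2.$$

Proposition 3.3 applies at level $k$, with the data $\alpha_k,\delta_k,h_k,h_{k+1}$. To see this, first suppose that $\log(1/\alpha_k)\le h_k/10$. The function $\alpha\mapsto\big(h_k-2\log\frac1{\alpha\delta_k}\big)/\alpha$ is decreasing for $\alpha\ge\alpha_k$, and its value at $\gamma_k$ is at least $\Lambda_ky_{k+1}$. So (I) holds.

Otherwise $\gamma_k>\alpha_k$, because $\log(1/\gamma_k)\le h_k/200$. So the initial type is $(1,0)$ and $k$ is an even level. The type at level $k$ is then $(n_k,n_{k-1})\bmod2=(0,1)$. Also $h_{k+1}\le h_k/\gamma_k\le h_ke^{h_k/200}$. So (II) holds.

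We call this sequence of renormalizations the **tower** for $t$.

A **$\theta$-graph** is the graph of a $1$-periodic real function whose Lipschitz constant and supremum norm are at most $\theta$. The **defect** of a graph $\Gamma$ is the length, per period, of the symmetric difference of $\Gamma$ and $F(\Gamma)$.

**Lemma 4.1.** *In Proposition 3.3, let $\Gamma_1$ be a $\theta$-graph, $\theta\le1/10$, which contains points $\zeta_0$ and $F_1(\zeta_0)$ with $0\le\operatorname{Re}\zeta_0<1$. Take the arc of $\Gamma_1$ from $\zeta_0$ to $\zeta_1=F_1(\zeta_0)+a$. Its image under $\Psi$, together with all integer translates, is a $((1+2\delta)\theta+C\delta^2)$-graph $\Gamma$, called the **lift** of $\Gamma_1$. Its defect is at most $\sup|\Psi'|$ times the defect of $\Gamma_1$.*

**Proof.** The endpoints of the image differ by $1$, and the bounds on the graph follow from property 3. Modulo $T$, the curve $F(\Gamma)$ is obtained from $\Gamma$ by removing $\Psi(\Gamma_1[\zeta_0,\zeta_0+1])$ and adding $\Psi(\Gamma_1[\zeta_1,\zeta_1+1])$. The removed arc equals $\Psi\big(F_1(\Gamma_1[\zeta_0,\zeta_0+1])+a\big)$ modulo $T$. This bounds the defect. ∎

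In particular, an invariant graph lifts to an invariant graph. Their rotation numbers satisfy $\rho>0$ and $1/\rho=a+\rho_1$.

**Lemma 4.2.** *A system which is admissible at every level of the tower has an invariant $C^1$ $\delta$-graph with rotation number $t$.*

**Proof.** There are infinitely many levels $K$ with $\alpha_K\le2/3$. At such a level, the periodic polygon with vertices $\Psi_K(0)$, $\Psi_K(1)$, $\Psi_K(0)+1$ is a $C\delta_K^2$-graph of bounded defect. It contains a point together with its image, the image lying to the right. Lifting preserves this property, since the lift then contains $\Psi(\zeta_0)$ and $\Psi(\zeta_0+1)$.

We therefore obtain a $\delta_k$-graph at each level $k\le K$. Its defect is at most $C\prod_{k\le i<K}\sup|\Psi_i'|$, which tends to zero as $K\to\infty$. A diagonal subsequence converges to invariant graphs $\Gamma_k$, each the lift of the next.

Their rotation numbers are positive and satisfy $1/\rho_k=a_{k+1}+\rho_{k+1}$, so $\rho_0=t$. For every $k$, the curve $\Gamma_0$ is locally a conformal image of the $\delta_k$-graph $\Gamma_k$. Since $\delta_k\to0$, it is $C^1$. ∎

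**Theorem 4.3.** *There is a constant $C_0$ such that the following holds for all small $\delta$. Consider a path of systems of height $h$ along which the drift passes from below $t-2\delta$ to above $t+2\delta$. Suppose either that*

- *the type is $(1,0)$, $t\in(0,1)$, and $h\ge C_0(Y(t)+\delta^{-4})$, or that*
- *the type is arbitrary, $t\in(-1,2)$, and $h\ge C_0(B(t\bmod1)+\delta^{-4})$.*

*Then some system on the path has an invariant $C^1$ $\delta$-graph with rotation number $t$.*

**Proof.** After shortening the path and composing $F$ and $S$ with powers of $T$, we may assume that $t\in(0,1)$. Take $\Lambda=400$ and a nearly optimal sequence $(\gamma_k)$. Then $h_0\le h$ if $C_0$ is large.

By property 1, some closed subpath consists of admissible systems and has periods $1/\alpha_0\pm\delta_0$ at its ends. The renormalized drifts at these ends are $\alpha_1\pm\delta_0+O(\delta_0^2)$. Since $0.99\delta_0>1.01\delta_1$, we can repeat the argument at level $1$, and so on. Lemma 4.2 applies to any point common to these nested subpaths. ∎

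**Proof of (a) ⇒ (b) ⇒ (c).** Lift $f$ to a univalent map $F$ commuting with $T$. By Koebe's theorem and periodicity, $|F'-1|\le1$ on $\Pi_{h/2\pi-C}$. The map $F$ commutes with $S(x)=\bar x+1/2$. Theorem 4.3, with a fixed $\delta$, applies to the path $(F+\omega,S)$. It yields an invariant $C^1$ curve $\Gamma$ for some $e^{2\pi i\omega}f$.

It remains to make the curve self-antipodal. Uniformizing one side of $\Gamma$ and reflecting gives an analytic circle diffeomorphism, so every orbit is dense in $\Gamma$ by Denjoy's theorem. Hence $\Gamma$ and $\mathcal A(\Gamma)$ are equal or disjoint. If they are disjoint, they bound an invariant annulus, and we take its core curve. This proves (b).

Now write $q^2=R^2e^{2\pi i\tau}$ and $z=(q/R)e^{2\pi ix}$. Then $f_q$ becomes
$$F(x)=x+\tau+\frac1{2\pi i}\log\frac{1-e^{2\pi ix}/R}{1+e^{-2\pi ix}/R}.\tag{7}$$
This satisfies $|F'-1|<1$ for $|\operatorname{Im}x|<\frac1{2\pi}\log(R/4)$, and so is injective there. Changing $\omega$ simply changes $\tau$. Thus (b) implies (c). ∎

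## 5. The Circle Map Attached to an Invariant Circle.

In this section and the next, $\Gamma$ is an invariant circle for $f=f_q$ with irrational rotation number $t$. Constants may depend on $f$ and $\Gamma$, but not on the level. We use the notation $I_k(x)$, $\ell_k(x)$ and the facts (A1)–(A4) from the Appendix.

Let $\Sigma$ be the side of $\Gamma$ containing $0$. The antipodal map interchanges the two sides, and $f$ preserves each side near $\Gamma$. The set $f^{-1}(\Gamma)\setminus\Gamma$ is compact, self-antipodal, and covers $\Gamma$ twice. So its part in $\Sigma$ covers $\Gamma$ exactly once, and is a Jordan curve bounding a disk $E_0\Subset\Sigma$. It follows that $f:\Sigma\setminus\overline{E_0}\to\Sigma$ is proper of degree two. Its critical points are $0$ and one other point.

Write $\mathbb T=\mathbb R/\mathbb Z$, and let $\mathbb A^+$ be the upper half of the cylinder $\mathbb A=\mathbb C/\mathbb Z$. Uniformizing $\Sigma\setminus\{0\}$ by $\mathbb A^+$, we obtain a proper degree two map
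$$g:\mathbb A^+\setminus\overline{E_0}\to\mathbb A^+.$$
It has one critical value $v$, and $g(x)=2x+O(1)$ near the upper end. We extend it across $\mathbb T$ by reflection. On $\mathbb T$ it is an analytic diffeomorphism with rotation number $t$.

The antipodal map induces a fixed point free involution $\iota$ of $\mathbb T$ which commutes with $g$. In the coordinate which makes $g$ a rotation, $\iota$ is the half turn. Since $\Gamma$ is a quasicircle, $\iota$ is quasisymmetric.

**Lemma 5.1.** *If $g^j$ is defined and injective near an essential Jordan curve $\Gamma'\subset\mathbb A^+$, then it is defined and injective on the annulus between $\mathbb T$ and $\Gamma'$.*

**Proof.** By induction it is enough to treat $j=1$ and to show that $g(\Gamma')$ is essential. There is only one critical value, so the preimage of a Jordan disk consists of disks. Hence $g(\Gamma')$ is essential.

If $v$ lay below $g(\Gamma')$, then the preimage of this curve would be a single curve covering it twice, because the upper end has degree two. So $v$ lies above it. The annulus below $g(\Gamma')$ therefore has two univalent preimages, one adjacent to $\mathbb T$ and one adjacent to $\partial E_0$. Being essential, $\Gamma'$ bounds the first. ∎

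**Lemma 5.2.** *For real $\omega$, the map $g-\omega$ has at most one attracting cycle on $\mathbb T$.*

**Proof.** This is Fatou's argument. Suppose that such a cycle does not attract the critical value. Take a small disk in its basin, centered on the cycle. The inverse branches along the cycle are all defined on the upper half of this disk, and by reflection on the whole disk. They omit $\overline{E_0}$, yet their derivatives at the center tend to infinity. This contradicts Koebe's theorem. ∎

The next lemma is where parity enters.

**Lemma 5.3.** *At every odd level $k\ge1$, we have $\ell_k\le Ca_{k+1}^{-c}\,\ell_{k-1}$ throughout $\mathbb T$.*

**Proof.** Write $n=n_k$, $a=a_{k+1}$ and $\kappa=\ell_k/\ell_{k-1}$. By (A2), $\kappa\le C$, so we may assume that $a$ is large. By (A3) and quasisymmetry,
$$\kappa(g^jx)\asymp\kappa(x)\quad(0\le j\le n),\qquad\kappa(\iota x)\le C\kappa(x)^c.$$
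Since $I_{k-1}(x)$ contains $a$ non-overlapping intervals $I_k(y)$, there is a point $x_1$ with $\kappa(x_1)\le C/a$. Let $\kappa$ take its maximum at $x_2$. Put
$$X_i=\{g^jx_i,\ g^j\iota x_i\ :\ 0\le j<n\}.$$
Then $\kappa\le\kappa_1=Ca^{-c}$ on $X_1$, and $\kappa\ge\kappa_2=c\,\kappa(x_2)^C$ on $X_2$. It suffices to bound $\kappa_2/\kappa_1$. Suppose that this ratio is very large.

Use the coordinate which makes $g$ a rotation. Since $n$ is odd, the $2n$ points of each $X_i$ lie within $\beta_k$ of the $2n$ points of a coset of $\frac1{2n}\mathbb Z$. By (A2), the values of $\kappa$ are comparable at points which are within $10\beta_k$ of each other. So $X_1$ and $X_2$ are more than $10\beta_k$ apart, and hence they alternate around the circle.

Assume that $g^n(x)>x+p_k$; the other case is symmetric. Put $Q=\int_{\mathbb T}\ell_{k-1}^{-2}\,dx$. By (A1) and (A2), $\sum_{i=1}^n1/\ell_{k-1}(g^ix)\asymp Q$ for all $x$. For $\omega>0$, the differences $e_j=g^j(x)-(g-\omega)^j(x)$ satisfy $e_{j+1}=g'(z_j)e_j+\omega$, with $z_j$ between the two orbits. If $\omega Q$ is small, then (A3), (A4) and induction give
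$$e_j\asymp\omega\,\ell_{k-1}(g^jx)\sum_{i=1}^j\frac1{\ell_{k-1}(g^ix)}\quad(1\le j\le n),\qquad\text{so}\qquad e_n\asymp\omega Q\,\ell_{k-1}(x).$$

Choose $\omega$ with $\omega Q$ close to $\sqrt{\kappa_1\kappa_2}$, which is small. Then $(g-\omega)^n(x)-x-p_k$ is negative on $X_1$ and positive on $X_2$. By Sard's theorem we may assume that its zeros are simple. So $g-\omega$ has at least $2n$ attracting points of period $n$. This contradicts Lemma 5.2. ∎

## 6. Necessity of the Arithmetic Condition.

Let $M_k$ be the supremum of the moduli of the annuli in $\mathbb A^+$ which have $\mathbb T$ as one boundary component, and on which $g^{3n_k}$ is defined and injective. These numbers are positive, finite and non-increasing. We will show that a large partial quotient forces a definite drop.

Fix $k$, and write $n=n_k$ and $G=g^{3n}$. On the real line we use the lift $g^{3n}-3p_k$. The critical values of $G$ lie in the set $P$ consisting of those points $v,g(v),\dots,g^{3n-1}(v)$ which are defined, and their mirror images. So $|P|\le6n$.

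A **branch** is a holomorphic right inverse of $G$. Branches can be continued along any path in $\mathbb A\setminus(\mathbb T\cup P)$. By reflection, the branch which preserves $\mathbb T$ extends to any disk which meets $\mathbb T$ and avoids $P$. For a disk $D$, let $\lambda D$ be the concentric disk $\lambda$ times as large.

For a non-critical point $z$, let $\phi_z$ be the branch taking $G(z)$ to $z$. Let $D_z$ be the largest disk with center $G(z)$ and radius $r(z)\le1/10$ to which $\phi_z$ extends. Locally, $r(z)$ is a $1$-Lipschitz function of $G(z)$. Define
$$u(z)=\log\frac{|G(z)-z|}{r(z)},$$
where distance is measured in $\mathbb A$.

The function $u$ is subharmonic where it is negative. Indeed, if $r(z_0)<1/10$, then $\phi_{z_0}$ fails to extend across some $p\in\partial D_{z_0}$. So $-\log r\ge-\log|G-p|$ near $z_0$, with equality at $z_0$. If $r(z_0)=1/10$, then $-\log r$ has a minimum at $z_0$.

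**Lemma 6.1.** *Let $A'\subset\mathbb A^+$ be an annulus bounded by $\mathbb T$ and an analytic curve, or let $A'$ be empty. If $u\le-L$ on $\mathbb T\cup\overline{A'}$, with $L\ge C$, then*
$$M_k\ge\operatorname{mod}A'+cL/n_k.$$

**Proof.** Fix a large absolute constant $L_0$, and assume $L\ge2L_0$. Let $\Omega$ be the component of $\{u<-L_0\}$ which contains $\mathbb T$.

**First Step (Flat branches).** Call a branch $\phi$ on a disk $D$ of radius $\rho\le1/10$ **$\eta$-flat** if $|\phi-\mathrm{id}|\le\eta\rho$ on $D$. If $\phi$ is $\frac1{10}$-flat, call the points of $\phi(\frac12D)$ **flat**. We need four facts.

**(F1)** *$G$ is injective on the set of flat points.* Suppose that $w$ lies in the middle halves of the disks of two $\frac1{10}$-flat branches $\phi_1$ and $\phi_2$, the second disk being at least as large as the first. By Rouché's theorem, $\phi_1(w)=\phi_2(w')$ for some $w'$. Applying $G$ gives $w'=w$.

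**(F2)** *If a branch on $D$ satisfies $|\phi-\mathrm{id}|\le\eta\rho$, with $\eta$ small, on a continuum in $0.9D$ of diameter at least $\rho/100$, then it is $C\eta^c$-flat on $0.9D$.* Koebe's theorem gives $|\phi-\mathrm{id}|\le C\rho$ on $0.95D$. Now apply Beurling's estimate and the two constants theorem.

**(F3)** *If $z$ is joined to $\mathbb T$ by a path on which $u\le-L'$, where $L_0\le L'\le L$, then $\phi_z$ is $Ce^{-cL'}$-flat on $0.9D_z$.* Follow the path, and then $\mathbb T$ if necessary, until the image under $G$ leaves $\frac12D_z$. Up to that point $r\le2r(z)$, so (F2) applies.

**(F4)** *If $\phi$ is $\eta$-flat on $D$, with $\eta$ and $\rho$ small, and if $6D$ avoids $P$, then $\phi$ extends to $4D$ and is $C\eta^c$-flat on $3D$.* By (F2), only the extension needs proof. It is clear if $4D$ misses $\mathbb T$. Otherwise let $\phi^*$ be the branch on $6D$ which preserves $\mathbb T$. If $|\phi^*-\mathrm{id}|\le e^{-L_0/2}\rho$ on $\mathbb T\cap5D$, then $\phi^*$ is $\frac1{10}$-flat on $D$ by (F2). If not, some $x\in\mathbb T$ has $G(x)\in5D$ and $r(x)\ge e^{L_0/2}\rho$. Then $\phi^*=\phi_x$ is $\frac1{10}$-flat on a much larger disk, by (F3). In either case $\phi^*=\phi$ by (F1).

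By (F3), all points of $\Omega$ are flat. Flat points lie in a bounded part of $\mathbb A$, independent of $k$, because $g(x)=2x+O(1)$ near the ends. They satisfy $|G'|\ge1/2$. They cannot approach the boundary of the domain of $G$, since there $G(z)$ tends to $\mathbb T$, contrary to (F1). Thus $\overline\Omega$ is a compact subset of the domain of $u$, and $u=-L_0$ on $\partial\Omega$.

**Second Step (Counting disks).** We claim that if $z\in\Omega$ and $r=r(z)<1/100$, then $10D_z$ contains two points of $P$ at distance at least $r/10$.

Otherwise $P\cap10D_z$ lies in a closed disk $E$ of radius $r/10$. Let $X$ be the closure of $4D_z\setminus3E$. This connected set is covered by the middle halves of a bounded number of disks of radius $r/100$ centered in $X$. Start with $\phi_z$ near a point of $X\cap0.4D_z$, and apply (F4) along chains of these disks. If $L_0$ is large, we get a $\frac1{10}$-flat branch on each of them. By (F1), these fit together to a branch $\phi$ near $X$.

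Suppose that $3E$ meets $2D_z$. The set $\phi(X)$ is joined to $\mathbb T$ through flat points. Hence there is an essential Jordan curve of flat points in $\mathbb A^+$ which lies above both $\phi(X)$ and its mirror image. By Lemma 5.1 and reflection, $G$ is defined and injective on an annulus containing $\phi(X)$. So $\phi$ extends over $3E$. Thus in all cases $\phi_z$ extends to $2D_z$. This contradicts the definition of $r(z)$, and proves the claim.

By comparison with a twice punctured plane, the hyperbolic density of $\mathbb A\setminus P$ is at least $c/r$ on such a disk $D_z$. So for each $z\in\Omega$, the disk $\frac1{20}D_z$ has either hyperbolic area or Euclidean radius at least $c$. The total hyperbolic area is $2\pi|P|\le12\pi n$. Hence a disjoint family of these disks has at most $Cn$ members. By Vitali's lemma, $G(\Omega)$ is covered by at most $Cn$ disks $\frac14D_z$ with $z\in\Omega$.

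**Third Step (The Dirichlet integral).** On $\frac12D_z$, the function $\max(u\circ\phi_z,-L_0-1)$ is subharmonic and takes values in $[-L_0-1,0]$. By Caccioppoli's inequality, its Dirichlet integral over $\frac14D_z$ is at most $C$. Set
$$e(s)=\int_{\Omega\cap\{s-1<u<s\}}|\nabla u|^2.$$
By conformal invariance and (F1), we have shown that $e(-L_0)\le Cn$.

For $s\le-L_0-1$, test $\Delta u\ge0$ against a piecewise linear function of $u$ which rises from $0$ to $1$ on $[s-1,s]$ and falls back to $0$ on $[-L_0-1,-L_0]$. This gives $e(s)\le e(-L_0)$. Therefore the function
$$\min\Big(1,\ \max\Big(0,\ \frac{u+L}{L-L_0}\Big)\Big)$$
has Dirichlet integral at most $Cn/L$ over $\Omega$. It vanishes on $\mathbb T\cup\overline{A'}$ and equals $1$ on $\partial\Omega$.

Let $\widehat\Omega$ be the annulus obtained by filling the holes of $\Omega\cap\mathbb A^+$, and extend the function by $1$ over these holes. This shows that $\operatorname{mod}(\widehat\Omega\setminus\overline{A'})\ge cL/n$. By Lemma 5.1, $G$ is injective on $\widehat\Omega$. The Grötzsch inequality completes the proof. ∎

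**Corollary 6.2.** *At an odd level $k\ge1$ with $a_{k+1}\ge C$, we have $M_k\ge c\log(a_{k+1})/n_k$.*

**Proof.** On $\mathbb T$ we have $|G(x)-x|\le C\ell_k(x)$ by (A2). Also $r(x)\ge c\,\ell_{k-1}(x)$, by (A2), (A4) and Koebe's theorem. Apply Lemma 5.3, and then Lemma 6.1 with $A'$ empty. ∎

**Lemma 6.3.** *At any level, suppose that $C\le K\le\min(a_{k+1},\ n_{k+1}M_{k+1})$, and put $\theta=(\log K)^{-1/2}$. Then*
$$M_k\ge(1-\theta)M_{k+1}+c\log(K)/n_k.$$

**Proof.** Take an annulus as in the definition of $M_{k+1}$, of modulus $M\ge M_{k+1}/2$. Double it across $\mathbb T$, and lift its uniformization to a real univalent map $\psi:\Pi_M\to\mathbb C$. Then $g^j\circ\psi$ is univalent for all $j\le3n_{k+1}$. By Lemma 6.1, it suffices to show that $u(\psi(\zeta))\le-c\log K$ whenever $|\operatorname{Im}\zeta|\le(1-\theta)M$, and then to let $M\to M_{k+1}$.

**First Step (On the circle).** There are $n_{k+1}$ non-overlapping intervals $I_k(y)$. So one of them, $I_k(x_*)$, has length at most $1/n_{k+1}\le2M/K$ in the coordinate $\psi^{-1}$. For $j<n_{k+1}$, Koebe's theorem shows that $g^j\psi(\Pi_M)$ contains the disk of radius $cK\ell_k(g^jx_*)$ about $g^jx_*$. The map $G$ is univalent on this disk, since $j+3n_k\le3n_{k+1}$.

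By (A1) and (A2), every real $x$ lies within $C\ell_k(x)$ of such a center, modulo $1$. So $G$ is univalent on the disk of radius $cK\ell_k(x)$ about $x$. This radius is bounded, because the disk omits the lifts of $E_0$. Since $G'(x)\asymp1$, we conclude that
$$|G(x)-x|\le C\ell_k(x)\le Cr(x)/K\qquad(x\in\mathbb R).\tag{8}$$

**Second Step (Off the circle).** Put $\xi=\operatorname{Re}\zeta$, $x=\psi(\xi)$, $z=\psi(\zeta)$ and $R=M\psi'(\xi)$. Then $R\le C$ by Koebe's theorem. Let $\Delta_\lambda$ be the disk of radius $\lambda M$ about $\xi$. Koebe's theorem also shows that $|\psi-x|\le CR\theta^{-2}$ on $\Delta_{1-\theta/4}$, and that $\psi(\Delta_{1-\theta/2})$ contains the disk $D$ of radius $\rho=c\theta^2R$ about $z$.

Suppose first that $R\le K^{-1/4}r(x)$. Then $|z-x|\le r(x)/10$. By (8) and (F3), the branch $\phi_x$ is $CK^{-c}$-flat on $0.9D_x$. This gives the required bound on $u(z)$.

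Suppose next that $R\ge K^{-1/4}r(x)$. Since $r$ is $C$-Lipschitz along $\mathbb R$, inequality (8) gives $|G-\mathrm{id}|\le CK^{-3/4}R$ on $[x-3R,x+3R]$. Let $N=\lfloor K^{1/2}\rfloor$. For $i\le N$ it follows that $|G^i\psi-\psi|\le CK^{-1/4}R$ on the real diameter of $\Delta_{1/2}$.

The maps $G^i\psi$ are univalent, so $|G^i\psi-\psi|\le CR\theta^{-2}$ on $\Delta_{1-\theta/4}$. In this disk, the diameter of $\Delta_{1/2}$ has harmonic measure at least $c\theta$ from each point of $\Delta_{1-\theta/2}$. Hence on $D$, for large $K$,
$$|G^i-\mathrm{id}|\le CR\theta^{-2}K^{-c\theta}=CR\theta^{-2}e^{-c/\theta}\le\rho/100\qquad(i\le N).$$

Now use Cartan's average $\Phi=\frac1N\sum_{i<N}G^i$. It satisfies $|\Phi'-1|\le1/50$ on $\frac12D$, and
$$\Phi(G(z))-\Phi(z)=(G^N(z)-z)/N.$$
Thus $|G(z)-z|\le\rho/N$, while $r(z)\ge\rho/2$. So $u(z)\le-\frac12\log K+C$. ∎

**Proof of (d) ⇒ (a).** Put $w_k=M_k/\beta_{k-1}$, so that $w_k\ge\alpha_kw_{k+1}$. Define an allowed sequence by
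$$\gamma_k=\alpha_k\ \text{ at odd levels},\qquad\gamma_k=\max\big(\alpha_k,\ \min(\tfrac12,\ 1/w_{k+1})\big)\ \text{ at even levels}.$$
Note that $\gamma_kw_{k+1}\le1$ whenever $\gamma_k>\alpha_k$. We claim that for all large $k$,
$$w_k+1+k^4\ \ge\ (1-2k^{-2})\,\gamma_kw_{k+1}+c\log(1/\gamma_k).\tag{9}$$

If $\log(1/\gamma_k)\le k^4$, this is clear from the preceding remarks. Otherwise there are two cases.

- If $w_{k+1}\ge1/\gamma_k$, apply Lemma 6.3 with $K=1/(2\gamma_k)$. This gives $w_k\ge(1-2k^{-2})\alpha_kw_{k+1}+c\log(1/\gamma_k)$. Since $\gamma_kw_{k+1}\le\alpha_kw_{k+1}+1$, inequality (9) follows.
- If $w_{k+1}<1/\gamma_k$, then the level must be odd. Corollary 6.2 gives $w_k\ge c\log(1/\gamma_k)$, and again (9) follows.

Fix a large $k_0$, and put $\pi_k=\gamma_0\cdots\gamma_{k-1}\prod_{k_0\le i<k}(1-2i^{-2})$. Multiplying (9) by $\pi_k$ and summing, we get
$$c\sum_{k\ge k_0}\pi_k\log(1/\gamma_k)\ \le\ \pi_{k_0}w_{k_0}+\sum_{k\ge k_0}\pi_k(1+k^4).$$
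The right side is finite by (2), and $\pi_k\asymp\gamma_0\cdots\gamma_{k-1}$. Hence $Y(t)<\infty$. Since (c) ⇒ (d) is trivial, this completes the proof of Theorem 1.3. ∎

## 7. Limbs and Fjords.

Formula (7), with $S(x)=\bar x+1/2$, defines systems of type $(1,0)$ which depend continuously on $(\tau,1/R)$. The point $\infty_\tau$ corresponds to the rigid system with drift $\tau$.

No map in $\mathcal H_0$ has an invariant graph. Indeed, every point off the Julia set tends to $0$ or $\infty$. So the graph would have to be the whole Julia curve, on which $f_q$ has degree three.

**Theorem 7.1.** *If $t$ is semi-Brjuno, then $\mathcal L_t$ contains a continuum joining $\infty_t$ to the circle $\log|q|=C(Y(t)+1)$. Every finite point of this continuum has an invariant circle with rotation number $t$.*

**Proof.** Fix a small $\delta$, and let $\log R_0=C(Y(t)+1)$. Consider the closed rectangle $|\tau-t|\le1/10$, $\ 0\le1/R\le1/R_0$. The parameters in it which have an invariant $\delta$-graph with rotation number $t$ form a compact set. By Theorem 4.3, this set meets every path between the two sides $\tau=t\pm1/10$. It therefore contains a continuum joining the other two sides. As in §4, its finite points have invariant circles.

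This continuum avoids $\mathcal H_0$, and meets the circle at infinity only at $\infty_t$. So it misses all the odd denominator rays and their landing points. Since the limbs are cut out by these rays [BBM, §7], it lies in $\mathcal L_t$. ∎

**Theorem 7.2.** *If $t$ is semi-Brjuno, then no path in $\mathcal H_0$ lands at $\infty_t$.*

**Proof.** Build the tower for $t$ with a large absolute constant $\Lambda$. A path landing at $\infty_t$, suitably shortened, gives a path of systems of height $h_0$ which starts at the rigid system with drift $t$. None of its later points has an invariant graph.

By Lemma 4.2, there is a first level $k$ at which some system on the path is not admissible. Stop the path when the period at level $k$ first equals $1/\alpha_k\pm\delta_k$. At level $k+1$, the drift then moves from $\alpha_{k+1}$ to a value at distance at least $0.99\delta_k$.

The Brjuno function is integrable. So the interval which the drift sweeps out contains an irrational $t'$ with
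$$0.3\delta_k\le|t'-\alpha_{k+1}|\le0.6\delta_k,\qquad B(t'\bmod1)\le C/\delta_k.$$
Since $h_{k+1}\ge\frac12\Lambda\delta_k^{-4}$, Theorem 4.3 applies at level $k+1$ to $t'$, with $\delta_k/10$ in place of $\delta$. It yields a system with an invariant graph of rotation number $t'$. This cannot be the initial rigid system. Lifting the graph to level $0$ by Lemma 4.1 gives a contradiction. ∎

**Remark 7.3. Degenerate Herman rings.** Let $t$ be semi-Brjuno but not Brjuno. A Herman ring in this family has Brjuno rotation number ([BBM]; this follows from [Sh] and [Y1]). Since orbits are dense in the invariant circles of Theorem 1.3, these circles therefore lie in the Julia set.

They are not round circles. Otherwise $f_q$ would commute with the half turn of the sphere which preserves that circle. This half turn would fix the superattracting points $0$ and $\infty$, forcing $q=0$.

We thus obtain $C^1$ degenerate Herman rings with non-Brjuno rotation number. By comparison, the smooth examples of Yang [Ya] have Brjuno rotation number, and the Herman quasicircles studied by Lim [L] have bounded type and contain critical points.

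Theorem 1.3 shows that when $Y(t)=\infty$ there are no invariant circles to block the way to infinity. It does not rule out other parameters in the limb, so the following remains unproved.

**Conjecture 7.4.** *If $t$ is irrational and $Y(t)=\infty$, then $\mathcal L_t=\{\infty_t\}$.* With Theorem 7.2, this would show that the irrational fjords occur exactly at the numbers which are not semi-Brjuno.

## Appendix. Distortion of analytic circle maps.

Let $g$ be an analytic circle diffeomorphism with irrational rotation number $t$. Let $I_k(x)$ be the interval between $x$ and $g^{n_k}(x)-p_k$, and let $\ell_k(x)$ be its length. The following facts, for $k\ge1$, go back to Denjoy; see [MS, Chapter I] or [Y2]. The constants depend only on $g$.

**(A1)** The map $g$ is topologically conjugate to the rotation through $t$. The intervals $I_k(x)$ and $I_{k-1}(x)$ lie on opposite sides of $x$. The intervals $I_{k-1}(g^jx)$ for $0\le j<n_k$, together with $I_k(g^jx)$ for $0\le j<n_{k-1}$, tile the circle.

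**(A2)** $(g^{n_k})'\asymp1$. Consequently $\ell_k\le C\ell_{k-1}$, and for $y\in I_k(x)$ we have $\ell_k(y)\asymp\ell_k(x)$ and $\ell_{k-1}(y)\asymp\ell_{k-1}(x)$.

**(A3)** For $0\le j\le3n_k$ and $m=k-1$ or $k$, we have $\ell_m(g^jx)\asymp(g^j)'(x)\,\ell_m(x)$.

By (A1) and (A2), $\sum_{j\le3n_k}\ell_{k-1}(g^jx)\le C$. Since $\log g'$ is Lipschitz in a complex neighborhood of the circle, this gives the following.

**(A4)** Suppose that $|z_i-g^i(x)|\le c\,\ell_{k-1}(g^ix)$ for a range of consecutive indices $0\le i<3n_k$. Then the product of the ratios $g'(z_i)/g'(g^ix)$ over this range is within $1/2$ of $1$. By (A3) and induction, it follows that $g^{3n_k}$ is univalent on the disk of radius $c'\ell_{k-1}(x)$ about $x$, for some $c'>0$.
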